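\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{xpl}{Example}
\def\ZZ{\mathbb Z}
\def\RR{\mathbb R}
\def\CC{\mathbb C}
\def\CP{\mathbb{CP}}
\def\CPb{\overline{\mathbb{CP}}_2}
\def\hyp{\mathcal H}
\def\DD{\mathcal D}
\def\so{\mathfrak{so}}
\def\fg{\mathfrak g}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title{Anti-Self-Dual $4$-Manifolds, Hyperbolic\\ Tangles, and the Signature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A simply connected compact $4$-manifold other than $S^4$ can only be anti-self-dual if its signature is negative. We show that, for the manifolds $m\CP_2\#k\CPb$, this is the only obstruction up to an additive constant: anti-self-dual metrics exist whenever $k-m\geq 56$, and whenever $k-m$ is even and at least $16$. In particular, there are simply connected anti-self-dual $4$-manifolds of signature $-16$ and arbitrarily large Euler characteristic. The metrics are obtained by desingularizing conformally flat orbifolds that are built from hyperbolic tangle exteriors.
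\end{abstract}

\section{Introduction}

On an oriented Riemannian $4$-manifold $(M,g)$, the Hodge star splits the Weyl curvature into two conformally invariant pieces $W_\pm$, and $g$ is called \emph{anti-self-dual} when $W_+$ vanishes. These are the metrics whose twistor spaces are complex manifolds \cite{AHS}, and the basic problem of the subject is to decide which compact $4$-manifolds carry them. One necessary condition comes from the signature formula
\[
12\pi^2\tau(M)=\int_M\left(|W_+|^2-|W_-|^2\right)d\mu .
\]
Together with Kuiper's theorem \cite{kuiper}, it shows that a simply connected example other than $S^4$ must have $\tau<0$. In the other direction, Taubes \cite{taubes} proved that, for any $M$, the manifold $M\#k\CPb$ is anti-self-dual for all sufficiently large $k$.

The distance between these two statements can be measured on the manifolds
\[
M_{m,k}=m\CP_2\#k\CPb ,
\]
which represent all the homeomorphism types of smooth, simply connected, non-spin compact $4$-manifolds. The necessary condition reads $k>m$. When $m=0$ it is also sufficient \cite{DF,floer,mcp2}. When $m>0$, explicit results have come from K\"ahler geometry, since scalar-flat K\"ahler surfaces are anti-self-dual. Many of these surfaces are found by resolving orbifolds of the following kind.

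\begin{xpl}
Let $C$ be a hyperelliptic curve of genus $\gamma\geq 2$. The product of its hyperbolic metric with the round metric on $S^2$ is locally conformally flat. Divide $C\times S^2$ by the product of the hyperelliptic involution and a half-turn. The quotient is a conformally flat orbifold with $4\gamma+4$ singular points modeled on $\RR^4/\pm1$. Its underlying space is simply connected, so Kuiper's theorem fails for orbifolds. Replacing each singular point by a copy of the Eguchi--Hanson space $T^*S^2$ produces $M_{1,4\gamma+5}$, together with a metric that is nearly anti-self-dual.
\end{xpl}

Working with orbifold ruled surfaces, Kim, LeBrun and Pontecorvo \cite{KLP} constructed scalar-flat K\"ahler metrics on $M_{1,k}$ for $k\geq14$, and Rollin and Singer \cite{RS1} reached $k\geq 10$. Connected sums \cite{DF} then give anti-self-dual metrics on $M_{m,k}$ for $k\geq 10m$. However, scalar-flat K\"ahler surfaces satisfy $2\chi+3\tau\leq 0$, and so do their connected sums and blow-ups. For $M_{m,k}$ this says that
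\begin{equation}\label{kahler}
k\geq 5m+4 .
\end{equation}
There is a second reason to expect that $k$ must grow faster than $m$. The expected dimension of the moduli space of anti-self-dual conformal classes is
\begin{equation}\label{index}
-\tfrac12(15\chi+29\tau)=7k-22m-15,
\end{equation}
and this is negative unless $k>22m/7$.

For $m=1$, inequality \eqref{kahler} remains necessary for the existence of an almost-K\"ahler anti-self-dual metric \cite{inyoung,delpezzo}. Bishop and LeBrun \cite{BL} asked whether this is a symptom of a deeper obstruction to the existence of general anti-self-dual metrics. We will show that no obstruction of this type holds for general $m$. The signature alone determines the answer, up to a bounded error.

\begin{main}\label{A}
The smooth manifold $m\CP_2\#k\CPb$ admits an anti-self-dual metric in each of the following cases:
\begin{itemize}
\item[\rm(i)] $k-m$ is even and $k-m\geq 16$;
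\item[\rm(ii)] $m$ is even and $k-m\geq 26$;
\item[\rm(iii)] $k-m\geq 56$.
\end{itemize}
\end{main}

Thus, for $m\geq1$, the least $k$ for which $M_{m,k}$ is anti-self-dual lies between $m+1$ and $m+16$. Equivalently, sixteen blow-ups suffice for $m(S^2\times S^2)$, however large $m$ may be. These manifolds have $2\chi+3\tau=4m-12$, so \eqref{kahler} fails by an arbitrarily large amount. Classical results on $4$-manifolds now give a more general statement.

\begin{main}\label{B}
Let $M$ be a smooth, compact, simply connected, non-spin $4$-manifold. Suppose that $\tau(M)\leq-56$, or that $\tau(M)$ is even and at most $-16$. Then $M$ is homeomorphic to an anti-self-dual manifold. Moreover, $M\#a(S^2\times S^2)$ admits an anti-self-dual metric for all sufficiently large $a$.
\end{main}

Our results leave open a strip of bounded width, and this strip contains the particular manifolds $M_{1,k}$, $k\leq 9$, discussed in \cite{BL}.

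The proof combines the two conformally flat models $\hyp^2\times S^2$ and $\hyp^3\times S^1$ that appear in \cite{BL}. We start from an $S^2$-bundle over a hyperbolic $2$-orbifold. Along $p$ partial sections, spaced evenly around the equator of $S^2$, we graft in $p$ copies of a $4$-manifold built from a hyperbolic $3$-manifold $X$. This increases $b_+$ and creates no new singular points. For the grafts to fit, $X$ needs a geodesic boundary surface with a very wide collar. For the result to be simply connected, we take $X$ to be a tangle exterior. Section \ref{tangles} shows that these demands are compatible, and Section \ref{orbifolds} carries out the grafting. In view of \eqref{index}, the deformation theory of the resulting orbifolds is heavily obstructed. But they have a dihedral symmetry, and Section \ref{obstructions} shows that the obstruction space has no vector invariant under a slightly larger group. Equivariant gluing then finishes the proof in Section \ref{gluing}.

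\section{Hyperbolic Tangles with Wide Collars}\label{tangles}

Fix an integer $q\geq2$. Only $q=2$ and $q=3$ will ultimately be needed. A \emph{tripod} is a tree consisting of three legs that meet at one vertex.

\begin{defn}
A \emph{$q$-tangle} is a disjoint union of $q$ tame tripods in the ball $D^3$ that meet $\partial D^3$ exactly in their $3q$ endpoints, and that are cyclically permuted by a rotation of order $q$. Its \emph{exterior} $X$ is the complement of an invariant open regular neighborhood.
\end{defn}

We write $\partial X=S\cup\Sigma$, where $S=X\cap\partial D^3$ is a sphere with $3q$ holes and $\Sigma$ consists of $q$ pairs of pants. The curves of $\partial S=\partial\Sigma$ are meridians of the legs, and will be called \emph{cuffs}. A \emph{return path} is a path with endpoints on $S$ that cannot be deformed into $S$ with its endpoints fixed.

\begin{thm}\label{collar}
Given $L>0$, there is a $q$-tangle whose exterior $X$ has a $\ZZ_q$-invariant hyperbolic metric with the following properties. The surfaces $S$ and $\Sigma$ are totally geodesic, they meet along the cuffs at a dihedral angle of at most $\pi/12$, and every return path has length greater than $L$.
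\end{thm}

The use of circle packings to close off an end of a hyperbolic manifold at a great distance is due to Brooks \cite{brooks}. Packings and fully augmented links were used to produce knots with prescribed geometric limits in \cite{FPS}; compare \cite{PS}. Our proof is in the same spirit. It begins with a variant of the length-area argument of Rodin and Sullivan \cite{rodin}.

Put $n=3q$, and let $\Delta$ be the regular ideal $n$-gon centered at the origin of the Poincar\'e disk. Its sides lie on the boundaries of $n$ round disks $B_1,\dots,B_n\subset\CC$, each tangent to the next. We call these the \emph{big} disks.

\begin{lem}\label{packing}
For each $\varepsilon>0$, there is a finite $\ZZ_n$-invariant packing of $\Delta$ by \emph{small} disks of hyperbolic radius less than $\varepsilon$, such that every interstice is bounded by three mutually tangent disks, big or small. One disk is centered at the origin, and no two tangent disks lie in the same orbit of $\ZZ_q\subset\ZZ_n$.
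\end{lem}

\begin{proof}
Triangulate an abstract $n$-gon by coning from its center, and subdivide each of the $n$ triangles into $K^2$ triangles in the usual way. For each side, add a vertex $b_i$ joined to all the vertices of that side. Join $b_i$ to $b_{i+1}$, and join every $b_i$ to one further vertex. This triangulates the sphere. A non-trivial element of $\ZZ_q$ rotates by at least three sectors in either direction, so it moves no vertex to an adjacent one.

By the Koebe--Andreev--Thurston theorem \cite{thurston}, this triangulation is the nerve of a circle packing which is unique up to M\"obius transformations. We may therefore assume that $\ZZ_n$ acts by rotations about $0$, and that the last disk contains $\infty$. Discard that disk. The disks of the $b_i$ are congruent, and their points of tangency lie on a circle orthogonal to all of them. After scaling and rotating they are the $B_i$, and the remaining disks pack $\Delta$.

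It remains to bound the radii. Write $a_v$ and $\lambda_v$ for the hyperbolic area and circumference of the small disk with vertex $v$. Since $\lambda_v^2=a_v^2+4\pi a_v$ and $\sum a_v\leq(n-2)\pi$, we have $\sum\lambda_v^2\leq C$. Here and below, constants depend only on $n$. Fix a small vertex $u$, and let $A_j$ be the set of vertices at graph distance $j$ from $u$ in the subdivided polygon. Then
\begin{equation}\label{growth}
|A_1|+\dots+|A_j|\leq Cj^2.
\end{equation}
There is also a $c>0$ such that, for $j\leq cK$, the ball of radius $j$ about $u$ meets at most two sides of the polygon, and these are adjacent.

For such $j$, let $R_j$ be the union of the small disks at distance less than $j$ from $u$ and all the interstices next to them. Its boundary lies on the circles of $A_j$ and on at most two adjacent sides of $\Delta$. Pass to the upper half-plane, with these sides vertical. The area form is $d(dx/y)$, and $dx/y$ has unit length and vanishes on vertical lines. Stokes' theorem therefore gives
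\[
a_u\leq\operatorname{area}(R_j)\leq\sum_{v\in A_j}\lambda_v ,
\qquad\text{so that}\qquad
\frac{a_u^2}{|A_j|}\leq\sum_{v\in A_j}\lambda_v^2 .
\]
By \eqref{growth} and the Cauchy--Schwarz inequality, $\sum_{J<j\leq2J}|A_j|^{-1}\geq 1/(4C)$ on each dyadic range. Summing over $j\leq cK$ now shows that $a_u^2\leq C'/\log K$. We finish by taking $K$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{collar}]
We first build a cusped manifold, and then fill its cusps.

\emph{Step 1: a graph exterior.} Regard the packing as lying in $\partial\hyp^3$. Each interstice determines a \emph{dual} disk, whose boundary passes through its three corners. Remove from $\hyp^3$ the half-spaces over the big and small disks, over the dual disks, and over the exterior of the unit disk. What remains is a right-angled ideal polyhedron $\Pi$ of finite volume \cite{AT,purcell}. Call a face \emph{white} if it comes from a big or small disk, and \emph{shaded} otherwise. The shaded faces are ideal triangles, except for an ideal $n$-gon $\Pi_0$ in the plane over the unit circle.

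Double $\Pi$ across its white faces. The result is a finite-volume hyperbolic manifold whose geodesic boundary consists of an $n$-punctured sphere $S$, which is the double of $\Pi_0$, and a thrice-punctured sphere for each interstice. Topologically, it is the exterior in $D^3$ of the trivalent graph $\Theta$ dual to the packing. This graph lies in the equatorial disk and has $n$ endpoints on $\partial D^3$. Its vertices correspond to the thrice-punctured spheres, and its edges to annular cusps. The group $\ZZ_q$ acts by rotations whose axis misses $\Theta$.

\emph{Step 2: from a graph to tripods.} Identify the three endpoints of $\Theta/\ZZ_q$ to a single vertex $o$. This gives a connected planar cubic graph. It has no bridge, because the two faces along any edge are distinct, by the last assertion of Lemma \ref{packing}. By Petersen's theorem it therefore has a perfect matching. Let $ov$ be the matched edge at $o$.

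For each other matched edge $e$, and each lift of $e$, glue together the thrice-punctured spheres at its two ends by an orientation-reversing isometry that matches the punctures belonging to $e$. We do this $\ZZ_q$-equivariantly. This is the usual gluing for fully augmented links \cite{purcell}. The edge $e$ closes up to become an unknotted \emph{crossing circle}, and the four adjacent edges join up into two strands that pass through a disk bounded by this circle. These disks are disjoint. There are two choices of isometry, which differ by a half-twist, and they give the two ways of pairing the edges at one end of $e$ with those at the other.

In the quotient, the unmatched edges now join up into closed curves, where we regard $o$ and $v$ as bivalent. Make the choices so as to minimize the number of these curves. The graph stays connected when $ov$ is deleted. So if there were more than one curve, two different curves would pass through some crossing circle, and changing our choice there would merge them. Hence there is only one curve. (This switching argument is due to Kotzig.) Together with $ov$, the curve forms three arcs from $o$ to $v$. We have thus produced one tripod in $D^3/\ZZ_q$, and it lifts to a $q$-tangle.

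Let $X_\infty$ be the glued hyperbolic manifold. It is the exterior of this tangle and the crossing circles. Its geodesic boundary consists of $S$ and $q$ thrice-punctured spheres. It has a torus cusp for each crossing circle and an annular cusp for each leg. Each annular cusp meets $S$ along exactly one of its two sides.

\emph{Step 3: return paths.} We claim that, if $\varepsilon$ is small enough, $X_\infty$ has no return path of length at most $2L$.

The dual disk of three small disks is inscribed in the hyperbolic triangle formed by their centers. The dual disk of two small disks and one big disk has a diameter joining their points of tangency with the big disk. In both cases its hyperbolic radius is at most $2\varepsilon$. Now the half-space over a disk of hyperbolic radius $r$ lies at distance $d$ from the plane of $\Pi_0$, where
\begin{equation}\label{shadow}
\sinh d\,\sinh r=1 .
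\end{equation}
So, for small $\varepsilon$, the only other faces within distance $2L$ of $\Pi_0$ are the $n$ big white faces and the $n$ shaded \emph{corner faces}, which come from the interstices at the ideal vertices of $\Delta$.

Consider a path of length at most $2L$ with endpoints on $S$. If it meets no corner face, then it stays in the two copies of $\Pi$, and passes between them only through big white faces. Orthogonal projection to $\Pi_0$ preserves those faces, and so deforms the path into $S$.

Otherwise, consider the first corner face that it meets. Use upper-half-space coordinates in which the two neighboring big faces lie in $x=0$ and $x=1$, and $\Pi_0$ lies in $y=0$. The corner face then lies in a plane $y=y_0$ with $y_0>1/(2\varepsilon)$. A point of this face within distance $2L$ of $\Pi_0$ has height at least $y_0/\sinh 2L$. Hence the whole lifted path has height at least $e^{-2L}y_0/\sinh2L$. But the covering group contains the translation $x\mapsto x+2$. For small $\varepsilon$, the Margulis lemma therefore places the path in the standard neighborhood of an annular cusp. This neighborhood deformation retracts to its intersection with $S$, and the claim follows.

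\emph{Step 4: Dehn filling.} Double $X_\infty$ across its whole geodesic boundary. Fill each crossing circle with slope $1/\ell$, and fill its mirror image with the mirror slope. Each annular cusp doubles to a torus cusp. Fill this along the double of an arc crossing the annulus, with cone angle $2\pi/\ell$ on the core. By Thurston's Dehn surgery theorem \cite{thurston}, \cite[Appendix B]{BP}, the resulting orbifold is hyperbolic for large $\ell$, the cores are geodesics, and the metrics converge to the cusped one on compact sets as $\ell\to\infty$. The deformed holonomy is determined by its surgery coefficients, and ours are invariant under $\ZZ_q$ and the reflection of the double. The deformation can therefore be performed equivariantly.

Let $X$ be one of the two halves cut out by the mirror of the reflection. Its boundary consists of geodesic surfaces $S$ and $\Sigma$ that meet at angle $\pi/\ell$. Filling a crossing circle merely inserts $\ell$ full twists in two strands, so $X$ is again the exterior of a $q$-tangle.

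Fix a compact truncation $X'$ of $X_\infty$, and a larger one $X''$ that contains its $2L$-neighborhood. For large $\ell$, the set $X''$ embeds almost isometrically in $X$, compatibly with $S$. The complement of $X'$ consists of solid tori that miss $S$, and wedges along the cuffs that deformation retract into $S$. A return path in $X$ must therefore meet $X'$. If its length were at most $L$, it would lie in $X''$, and would give a return path in $X_\infty$ of length at most $2L$. This contradicts Step 3.
\end{proof}

\section{Constructing Conformally Flat Orbifolds}\label{orbifolds}

Write $\RR^{5,1}=\RR^{2,1}\oplus\RR^3$, and let $e_1,e_2,e_3$ be the standard basis of $\RR^3$. The subspaces $\RR^{2,1}$ and $\RR^{2,1}\oplus\RR e_1$ determine hyperbolic spaces $\hyp^2\subset\hyp^3$, and subgroups $SO_+(2,1)\times SO(3)$ and $SO_+(3,1)\times SO(2)$ of the M\"obius group $SO_+(5,1)$. These act by isometries on the two conformal models
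\[
S^4-S^1=\hyp^2\times S^2,\qquad S^4-S^2=\hyp^3\times S^1 .
\]
To compare the models, let $\rho$ be the signed distance from $\hyp^2$ in $\hyp^3$. Orthogonal projection and $\rho$ identify $\overline{\hyp^3}-\partial\hyp^2$ with $\hyp^2\times[-\infty,\infty]$, and
\[
g_{\hyp^3}+dt^2=\cosh^2\!\rho\,\left[g_{\hyp^2}+\sech^2\!\rho\,(d\rho^2+dt^2)\right].
\]
So $(\rho,t)$ are Mercator coordinates on $S^2$, with $\rho=\infty$ at $e_1$.

If $E$ is a subset of a conformally compactified hyperbolic $3$-manifold, let $\langle E\rangle$ denote $E\times S^1$ with the circles over points at infinity collapsed. For a torsion-free convex cocompact group $\Gamma\subset SO_+(3,1)$ with limit set $\Lambda(\Gamma)$, we then have, as in \cite[\S3]{BL},
\[
\big\langle(\overline{\hyp^3}-\Lambda(\Gamma))/\Gamma\big\rangle=(S^4-\Lambda(\Gamma))/\Gamma .
\]

Now fix $p\geq1$. Let $D_p\subset SO(3)$ be the dihedral group generated by the rotation through $2\pi/p$ about $e_3$ and the half-turn $s=\operatorname{diag}(1,-1,-1)$. The orbit of $e_1$ has $p$ points, and its stabilizer is $\{1,s\}$. Choose $w\geq2$ so large that the $p$ images of the cap
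\[
B=\{\rho\geq w\}\subset S^2
\]
are disjoint. Let $X$ be given by Theorem \ref{collar} with $L=2w+1$, and set
\[
G=D_p\times\ZZ_q .
\]

We first construct an orbifold that does not involve the interior of $X$. Choose two legs of each tripod, and fold each of the corresponding $2q$ cuffs of $S$ onto an interval by an isometric reflection. Make these choices $\ZZ_q$-equivariantly. The result is a hyperbolic orbifold $\widehat S$ with $4q$ cone points of angle $\pi$ and $q$ geodesic boundary circles. Its underlying surface $R$ is a sphere with $q$ holes.

The Fuchsian group $\widehat F$ of $\widehat S$ is obtained from $F=\pi_1(S)$ by amalgamating an infinite dihedral group along each folded cuff. Hence there is a character $\nu:\widehat F\to\{\pm1\}$ that is trivial on $F$ and equals $-1$ on each half-turn. Embed $\widehat F$ in $SO_+(2,1)\times SO(3)$ by
\[
\gamma\longmapsto\big(\gamma,\operatorname{diag}(\nu(\gamma),\nu(\gamma),1)\big),
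\]
and put $N_0=(S^4-\Lambda(\widehat F))/\widehat F$. This compact conformally flat orbifold consists of a flat $S^2$-bundle over $\hyp^2/\widehat F$ and $q$ circles at infinity. It contains the product $\Int S\times S^2$. It has $8q$ singular points, namely the points $\pm e_3$ over the cone points, and each is modeled on $\RR^4/\pm1$. Since $D_p$ commutes with $\widehat F$, the group $G$ acts on $N_0$. Finally, $N_0$ is the boundary of the associated $D^3$-bundle $Y_0\to\widehat S$.

Next we prepare the graft. Since $X$ is compact with convex boundary, its universal cover is a convex set $\widetilde X\subset\hyp^3$, and $\Gamma=\pi_1(X)$ is convex cocompact. We arrange that $\widetilde X\subset\{\rho\geq0\}$, and that $\hyp^2$ contains the lift $\widetilde S$ of $S$ whose stabilizer is $F$. Set
\[
\overline X=(\overline{\hyp^3}-\Lambda(\Gamma))/\Gamma,\qquad
\overline X_F=(\overline{\hyp^3}-\Lambda(F))/F .
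\]
Let $S_0\subset S$ be the compact surface obtained by removing a thin collar of $\partial S$, of width less than $1$, and let
\[
V=\overline X_F-\big(\Int S_0\times(w,\infty]\big).
\]
The next lemma verifies the hypothesis of a Klein--Maskit combination \cite{maskit}.

\begin{lem}\label{embed}
The covering map $\hyp^3/F\to\hyp^3/\Gamma$ induces a conformal embedding of a neighborhood of $V$ into $\overline X$.
\end{lem}

\begin{proof}
Along each boundary geodesic of $\widetilde S$, the set $\widetilde X$ is contained in a wedge of angle at most $\pi/12$. This has two consequences. First, orthogonal projection to $\hyp^2$ maps $\widetilde X$ into $\widetilde S$. Second, every point of $\Lambda(\Gamma)-\Lambda(F)$ has the form $(x,\infty)$, where $x\in\widetilde S$ lies at distance more than $2$ from $\partial\widetilde S$. Indeed, an ideal point at angle $\phi$ in such a wedge projects to a point at distance $\operatorname{arcsinh}(\cot\phi)$ from its edge, and $\cot(\pi/12)>\sinh2$.

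Let $U=\Int\widetilde S_0\times(w,\infty]$ and $\widetilde V=\overline{\hyp^3}-U$. The second observation shows that $\widetilde V\cap\Lambda(\Gamma)=\Lambda(F)$. So the covering map extends to a local diffeomorphism near the compact set $V$. It remains to show that $\gamma\widetilde V\cap\widetilde V=\varnothing$ for $\gamma\in\Gamma-F$.

The faces $\widetilde S$ and $\gamma\widetilde S$ are at distance at least $2w+1$, since a path between them projects to a return path. By the first observation, the shortest segment joining them is perpendicular to both $\hyp^2$ and $\gamma\hyp^2$. Its perpendicular bisector divides $\overline{\hyp^3}$ into two closed half-spaces. Let $H$ be the one containing $\gamma\hyp^2$. Then $\rho>w$ on $H$, so by \eqref{shadow} its projection to $\hyp^2$ has diameter less than $1$. But $H$ contains points of $\Lambda(\Gamma)-\Lambda(F)$. Its projection therefore lies in $\Int\widetilde S_0$, and $H\subset U$. By symmetry, the other half-space lies in $\gamma U$. Thus $U\cup\gamma U=\overline{\hyp^3}$, as required.
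\end{proof}

Let $W$ be the closure of $\overline X-V$. It meets $V$ along
\[
\Phi=(S_0\times\{w\})\cup(\partial S_0\times[w,\infty]).
\]
Now $V$ is a product region between $\Phi$ and the subsurface of $\partial\overline X$ that faces $S$. After rounding corners, we can therefore identify $(W,\Phi)$ equivariantly with $(X,S)$.

By Lemma \ref{embed}, a neighborhood of the hypersurface $\langle\Phi\rangle\subset\langle\overline X\rangle$ is conformally identified with a neighborhood of $\partial(S_0\times B)\subset N_0$. Under this identification, $\langle W\rangle$ lies on the same side as $S_0\times B$. We can thus replace $S_0\times B$ by $\langle W\rangle$. The identification commutes with $\ZZ_q$, and also with $s$, which acts on $\langle\overline X\rangle$ by $t\mapsto t+\pi$. Transporting it by $D_p$, we make the same replacement for all $p$ caps.

The result is a compact, oriented, conformally flat orbifold $N=N_{p,q}$ on which $G$ acts conformally, preserving the orientation. It has the same $8q$ singular points as $N_0$. Since $\langle W\rangle\cong(X\times S^1)\cup(\Sigma\times D^2)$, we have, equivariantly,
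\begin{equation}\label{Y}
N=\partial Y,\qquad Y=Y_0\cup\bigsqcup_{i=1}^p\,(X\times D^2),
\end{equation}
where the $i$th copy of $S\times D^2$ is attached to the $i$th image of $S_0\times B$.

\begin{prop}\label{topology}
Replacing each singular point of $N_{p,q}$ by a copy of $T^*S^2$ yields a manifold diffeomorphic to $M_{m,m+8q}$, where $m=(p-1)(q-1)$.
\end{prop}

\begin{proof}
Let $D$ be one of the $2q$ disks of $R-\Int S_0$ that contain a folded cuff. Over $D$, the orbifold $N_0$ is a complex orbifold ruled surface with four $A_1$ singularities, and our operation is the minimal resolution. The fiber over each cone point becomes a chain of rational curves with self-intersections $-2,-1,-2$. Two contractions turn such a chain into a smooth fiber. The second contraction can be made in two ways, which differ by an elementary transformation, and hence by the generator of $\pi_1(SO(3))$. We can therefore arrange that the given trivialization over $\partial D$ extends over $D$. The resolved region is thus $(D\times S^2)\#4\CPb$, relative to its boundary.

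It follows that the resolution of $N$ is $\partial Y'\#8q\CPb$, where $Y'$ is defined as in \eqref{Y}, but with $R\times D^3$ in place of $Y_0$. By absorbing collars, we can describe $Y'$ as $R\times D^3$ with $p$ copies of $X^+\times D^2$ attached along $R\times D^2$, where
\[
X^+=(R\times[0,1])\cup_{S\times\{1\}}X .
\]
Now $X^+$ is obtained from $X$ by attaching $2$-handles along the meridians of two legs of each tripod. It is therefore the exterior of $q$ disjoint arcs in $D^3$, each of which has only one end on the boundary. Such arcs can be retracted, however they are tangled. So $X^+$ is a ball, and $R$ is a sphere with $q$ holes in its boundary. This means that $X^+$ is $R\times[0,1]$ with $2$-handles attached along curves parallel to $q-1$ of the boundary circles of $R$.

Thus $Y'$ is obtained from $R\times D^3=\natural^{q-1}(S^1\times D^4)$ by attaching $p$ families of $q-1$ two-handles. The attaching circles of each family represent the free generators of $\pi_1(R)$. Homotopic links of circles in a $4$-manifold are isotopic. Hence the first family cancels the $1$-handles, and the other $m$ handles are attached to $D^5$ along an unlink. So $\partial Y'$ is a connected sum of $m$ sphere bundles over $S^2$. Since either such bundle becomes $M_{1,2}$ when blown up, the result follows.
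\end{proof}

\section{Obstructions and Twisted Cohomology}\label{obstructions}

For a compact anti-self-dual orbifold $N$, let $\DD$ denote the linearization of $W_+$, acting on trace-free symmetric tensors. The operator $\DD\DD^*$ is elliptic, and the \emph{obstruction space} is
\[
H^2_+(N)=\ker\DD^* .
\]
If $N$ is conformally flat, its local conformal Killing fields form a local system with fiber $\so(5,1)$, which we denote by $\fg$. Cohomology with local coefficients will be understood in the orbifold sense. Since our coefficients are real vector spaces, Poincar\'e duality holds as usual, and taking invariants under a finite group is exact.

\begin{lem}\label{inject}
If $N$ is a compact oriented conformally flat $4$-orbifold, then $H^2_+(N)$ injects naturally into $H^2(N;\fg)$.
\end{lem}

\begin{proof}
The deformation complex of Gasqui and Goldschmidt \cite{GG} is a fine resolution of $\fg$. In dimension four it has the form \cite{GP}
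\[
TN\xrightarrow{\ \mathcal K\ }\odot^2_0\Lambda^1\xrightarrow{\ \mathcal C\ }
\odot^2_0\Lambda^+\oplus\odot^2_0\Lambda^-\xrightarrow{\ \mathcal C^*\star\ }
\odot^2_0\Lambda^1\xrightarrow{\ \mathcal K^*\ }\Lambda^1 ,
\]
where $\mathcal K$ is the conformal Killing operator and $\mathcal C$ is the linearized Weyl curvature. If $Z\in H^2_+(N)$, then $\mathcal C^*{\star}Z=\DD^*Z=0$, so $Z$ defines a class in $H^2(N;\fg)$. If this class vanishes, then $Z=\mathcal Ch$ for some $h$, and $\|Z\|^2=(Z,\DD h)_{L^2}=0$.
\end{proof}

We will also need a fact about hyperbolic $3$-manifolds. Menal-Ferrer and Porti \cite[Theorem 0.1]{MP} prove that, if the interior of a compact oriented $3$-manifold $Q$ has a complete non-elementary hyperbolic metric, then restriction gives an isomorphism
\begin{equation}\label{porti}
H^2(Q;\so(3,1))\cong H^2(\partial Q;\so(3,1)).
\end{equation}

\begin{lem}\label{onto}
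The composition
\[
H^1(\widehat S;\so(2,1))\longrightarrow H^1(S;\so(2,1))\longrightarrow H^2(X,S;\so(3,1))
\]
of restriction with the connecting homomorphism is surjective.
\end{lem}

\begin{proof}
The cokernel of the first map injects into $H^2(\widehat S,S_0;\so(2,1))$. By excision and duality, this is dual to a sum of spaces $\so(2,1)^{D_\infty}$, one for each folded cuff. Each group $D_\infty$ is generated by half-turns about two distinct points, and so centralizes no non-zero element of $\so(2,1)$. The first map is therefore onto.

For the second, let $Q$ be the double of $X$ across $S$, and let $\iota$ be its reflection. Then $Q$ has convex boundary, so its interior has a complete hyperbolic metric with the same holonomy. Each component of $\partial Q$ contains a geodesic pair of pants, so its holonomy fixes no non-zero element of $\so(3,1)$. By duality and \eqref{porti}, $H^2(Q;\so(3,1))=0$. Consequently,
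\[
H^1(S;\so(3,1))^\iota\longrightarrow H^2(Q,S;\so(3,1))^\iota
\]
is onto. Since $\iota$ fixes $S$ pointwise, and its centralizer in $\so(3,1)$ is $\so(2,1)$, the left side is $H^1(S;\so(2,1))$. Since $\iota$ interchanges the two copies of $X$, the right side is $H^2(X,S;\so(3,1))$.
\end{proof}

\begin{thm}\label{vanish}
For all $p\geq1$ and $q\geq2$, we have $H^2_+(N_{p,q})^G=0$.
\end{thm}

\begin{proof}
The representations of $\widehat F$ and $\Gamma$ in $SO_+(5,1)$ agree on $F$. The local system $\fg$ therefore extends equivariantly over the $5$-orbifold $Y$ of \eqref{Y}. In the exact sequence
\[
H^2(Y;\fg)\longrightarrow H^2(N;\fg)\longrightarrow H^3(Y,N;\fg),
\]
the outer terms are dual to one another, by means of the Killing form. By Lemma \ref{inject}, it thus suffices to prove that $H^2(Y;\fg)^G=0$.

The group $\widehat F$ is virtually free, so $H^2(Y_0;\fg)=0$. Hence $H^2(Y;\fg)^G$ is the cokernel of
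\begin{equation}\label{connecting}
H^1(Y_0;\fg)^G\longrightarrow H^2(Y,Y_0;\fg)^G .
\end{equation}
The group $G$ permutes the $p$ copies of $X\times D^2$ transitively, with stabilizer $\{1,s\}\times\ZZ_q$. The element $s$ fixes $X\times\{0\}$ pointwise, and its centralizer in $\so(5,1)$ is $\so(3,1)\oplus\so(2)$. Both $\Gamma$ and $\ZZ_q$ act trivially on $\so(2)$. The target of \eqref{connecting} is therefore
\[
H^2(X,S;\so(3,1))^{\ZZ_q}\oplus H^2(X,S;\RR)^{\ZZ_q}.
\]

Using the ball $X^+$ from the proof of Proposition \ref{topology}, we find that
\[
H^2(X,S;\RR)\cong H^2(X^+,R;\RR)\cong H^1(R;\RR).
\]
Since $R/\ZZ_q$ is a disk, the second summand vanishes. On the other hand, $D_p$ acts trivially on $\widehat S$ and on $\so(2,1)$, so the source of \eqref{connecting} contains $H^1(\widehat S;\so(2,1))^{\ZZ_q}$. By Lemma \ref{onto}, this maps onto the first summand.
\end{proof}

\section{Equivariant Desingularization}\label{gluing}

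Gluing theorems for unobstructed anti-self-dual manifolds are due to Donaldson and Friedman \cite{DF} and Floer \cite{floer}. They were extended to orbifolds by LeBrun and Singer \cite{LS2} and Kovalev and Singer \cite{KS}. The use of symmetry to avoid an obstruction is also a familiar device; see, for example, \cite{RS2}. Since we assume only that the invariant obstructions vanish, we include the argument.

\begin{prop}\label{glue}
Let $N$ be a compact, possibly disconnected, anti-self-dual orbifold with isolated singularities. Let a finite group $G$ act on $N$ by orientation-preserving conformal maps, with $H^2_+(N)^G=0$. Suppose we are given finitely many disjoint pairs of points, which together include all the singular points, and an orientation-reversing isometry between the tangent cones at each pair. If these data are $G$-invariant, then the manifold obtained by forming a generalized connected sum at each pair admits an anti-self-dual metric.
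\end{prop}

\begin{proof}
Use an invariant metric in the conformal class. Let $r$ be an invariant function that is positive away from the marked points, and equals the distance to them nearby. With $t=-\log r$, the metric $r^{-2}g$ has cylindrical ends, on which it differs from a product by $O(e^{-2t})$. We regard variations of the metric as endomorphisms, and Weyl curvature as an endomorphism-valued $2$-form, so that $\DD$ is conformally invariant. Fix a large $j$, and let $E^j=e^{-t/2}C^{j,\alpha}$ denote the weighted cylindrical H\"older spaces of $G$-invariant sections.

We claim that $\DD:E^{j+2}\to E^j$ has a bounded right inverse. If $f\in E^j$ has norm $1$, then $|f|_g=O(r^{-3/2})$. By hypothesis, $h=\DD^*(\DD\DD^*)^{-1}f$ solves $\DD h=f$ and $\mathcal K^*h=0$ on $N$. The operator $f\mapsto h$ is pseudodifferential of order $-2$. Its kernel is $O(\mathrm{dist}^{-2})$, and the derivative of its kernel is $O(\mathrm{dist}^{-3})$. Hence $h=h(0)+O(r^{1/2})$ near each marked point. Subtract $\mathcal K\xi$ from $h$, where $\xi$ is a cut-off linear vector field with $\mathcal K\xi(0)=h(0)$. This does not change $\DD h$, and the new solution is $O(r^{1/2})$. Schauder estimates on dyadic annuli then bound its norm in $E^{j+2}$, proving the claim.

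Now join each pair of ends by setting $t+t'=2T$, and interpolate between the two metrics where $|t-T|\leq1$. This gives an invariant metric $g_T$, with geometry bounded uniformly in $T$. Use the weight $e^{-\min(t,t')/2}$ on the necks. Then $W_+(g_T)$ has norm $O(e^{-3T/2})$.

Given an invariant section on the glued manifold, split it by a partition of unity at the middle of each neck, and apply the above right inverse. Cut off the result where $3T/2\leq t\leq 3T/2+1$ on each end, and transplant it to the glued manifold. On its support, the glued and unglued metrics differ by $O(e^{-T})$. The cut-off contributes a relative error $O(e^{-3T/4}/e^{-T/4})=O(e^{-T/2})$. So, for large $T$, the linearization of $W_+$ at $g_T$ has a right inverse on invariant sections that is bounded independently of $T$.

Because the weight is bounded above, the nonlinear terms satisfy quadratic estimates that are also uniform in $T$. The contraction mapping principle therefore yields an anti-self-dual metric of class $C^{j+2,\alpha}$. Its conformal class is smooth in a compatible atlas, by the Newlander--Nirenberg theorem applied to its twistor space.
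\end{proof}

Both $\CPb$ and the one-point orbifold compactification of the Eguchi--Hanson space have $H^2_+=0$ \cite{DF,LS2}. Each has an isometric action of the $2$-torus. For one parity class in Theorem \ref{A}(iii), we need a third building block.

\begin{lem}\label{block}
The manifold $M_{1,11}$ has an anti-self-dual metric with $H^2_+=0$, together with an isometric $O(2)$-action. This action has a fixed point at which it is generated by $(z_1,z_2)\mapsto(z_1,e^{i\theta}z_2)$ and complex conjugation.
\end{lem}

\begin{proof}
Rollin and Singer \cite[Theorem A]{RS2} prove that the iterated blow-up of a non-sporadic, parabolically polystable ruled surface with rational weights admits a scalar-flat K\"ahler metric, provided the base orbifold has negative Euler characteristic. Take $\CP_1\times\CP_1$ with parabolic points over four real points of the base. Put two on the zero section and two on the infinity section, with weights $\frac12$ and $\frac13$ on each section. These two sections have slope $0$, and every other section has slope at least $\frac13$. Each of the two carries a weight not of the form $1-1/d$, so the structure is not sporadic. The base has orbifold Euler characteristic $-\frac13$. The iterated blow-up involves $2+3+2+3=10$ points, so we obtain a scalar-flat K\"ahler metric $g$ on $M_{1,11}$. Every compact non-minimal scalar-flat K\"ahler surface has $H^2_+=0$ \cite{LS1,KLP}.

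The identity component of the automorphism group is the fiberwise $\CC^*$. By the Lichnerowicz--Matsushima theorem, its unit circle acts isometrically. Complex conjugation $\kappa$ acts by $-1$ on $H^2$, so $\kappa^*g$ is scalar-flat K\"ahler in the same K\"ahler class as $g$. Such metrics are unique up to the identity component of the automorphism group \cite{BB}, so $\kappa^*g=\lambda^*g$ for some $\lambda\in\RR^+\subset\CC^*$. Since $\kappa$ is an involution that commutes with $\lambda$, it follows that $\lambda^2$ is an isometry. The isometry group is compact, so $\lambda=1$. A general real point of the zero section is now the required fixed point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
We apply Proposition \ref{glue} to the disjoint union of $N=N_{p,q}$ and suitable building blocks. Its hypothesis holds by Theorem \ref{vanish}. To attach blocks along an orbit $Gx$, it suffices to make the stabilizer $G_x$ act on one block, fixing a point whose tangent cone is equivariantly isometric to the one at $x$ with the opposite orientation. Three kinds of orbits will be used.

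(a) The stabilizer of a singular point is $\ZZ_p$, which acts diagonally on $\CC^2/\pm1$. The map $(z_1,z_2)\mapsto(\bar z_1,z_2)$ reverses orientation and normalizes the diagonal torus. We can therefore attach Eguchi--Hanson spaces at all the singular points. By Proposition \ref{topology}, this produces $M_{m,m+8q}$, with $m=(p-1)(q-1)$.

(b) Let $x\in S$ be a fixed point of $\ZZ_q$. The points $(x,\pm e_3)$ lie outside the grafts and form an orbit of size $2$. Their stabilizer $\ZZ_p\times\ZZ_q$ acts diagonally on $\CC^2$. We can thus attach to each of them a chain of $j$ copies of $\CPb$, joined at fixed points of the torus action. This increases $k$ by any even number $2j$.

(c) A point on one of the circles at infinity of $N_0$ has an orbit of size $q$. Its stabilizer $D_p$ acts on the tangent space as $\RR e_0\oplus\RR^3$, fixing $e_0$. In the complex coordinates $z_1=x_0+ix_3$ and $z_2=x_1+ix_2$, this action is generated by a rotation of $z_2$ and complex conjugation. It commutes with the reflection $x_0\mapsto-x_0$. Along any such orbit we can therefore attach $q$ copies of $\CPb$, or $q$ copies of the block of Lemma \ref{block}.

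Take $q=2$ and $p=m+1$. Then (a) and (b) prove (i).

Take $q=3$. Then $m=2p-2$ is an arbitrary even number, and (a) gives $k-m=24$. By (b) and (c), we can increase $k$ by any sum of twos and threes. This proves (ii).

Finally, attach three copies of $M_{1,11}$ along one more orbit of type (c). This increases $m$ by $3$ and $k-m$ by $30$, and so proves (iii) for odd $m\geq3$. The case of even $m$ is contained in (ii), and the case $m=1$ is contained in \cite{RS1}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
The intersection form of $M$ is odd. It is diagonal, by the classification of indefinite forms or by Donaldson's theorem \cite{donaldson}. So it is the form of some $M_{m,k}$ covered by Theorem \ref{A}(i) or (iii), and $M$ is homeomorphic to $M_{m,k}$ by Freedman's theorem \cite{freedman}. By Wall's theorem \cite{wall}, $M\#a(S^2\times S^2)$ is diffeomorphic to $M_{m,k}\#a(S^2\times S^2)=M_{m+a,k+a}$ for all large $a$. Theorem \ref{A} applies to this manifold too.
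\end{proof}

We close with some comments on these metrics. By \eqref{index}, the expected dimension of the moduli space on $M_{m,m+16}$ is $97-15m$. For large $m$, every anti-self-dual metric on this manifold is therefore obstructed, and none could have been produced by gluing unobstructed pieces. For $m\geq2$, our manifolds admit no symplectic structure \cite{taubesSW}, so the metrics are not conformally almost-K\"ahler. Their Yamabe constants are negative, since otherwise the Weitzenb\"ock formula would make their self-dual harmonic forms parallel.

The constants in Theorem \ref{A} are unlikely to be optimal. The number $16$ is the cost of folding four cuffs, at four blow-ups each. The larger constants arise because $G$ has no fixed point in $N$ at which a single blow-up could be made. It remains to decide what happens for small $k-m$, and in particular for $\CP_2\#k\CPb$ with $2\leq k\leq9$. The spin case also lies outside our construction, because each folded cuff contributes spheres of self-intersection $-1$. It is natural to ask whether $K3\#a(S^2\times S^2)$ is anti-self-dual for all large $a$.

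\end{document}
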